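\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\T{\mathbb{T}}
\def\1{\mathbf{1}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cV{\mathcal{V}}
\newcommand{\Tile}{\operatorname{Tile}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Layering of translational tilings]{Layering and long-range order of translational tilings by measurable sets}
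\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{52C22, 52C23, 42B10}

\begin{abstract}
The periodic tiling conjecture is false in high dimensions, and it is natural to ask how much order a single translational tile must still impose. We prove that, in every dimension, every tiling of $\R^d$ by translates of a bounded measurable set is contained in a bounded number of \emph{layered lattices}. These are the sets obtained from a lattice by sliding its layers, then the layers inside each layer, and so on down to its rows. In particular, every tiling lies on finitely many families of equally spaced hyperplanes, has Bragg peaks, and is never weakly mixing. The main step is to show that any such tiling is also a tiling by a box spline. Moreover, the sliding cannot be dispensed with: in all large dimensions we construct a polyhedral tile with integer vertices, none of whose tilings is contained in a finitely generated group.
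\end{abstract}

\maketitle

\section{Introduction}

A bounded measurable set $\Omega\subset\R^d$ is a \emph{translational tile} if there is a countable set $T\subset\R^d$ for which the sets $\Omega+t$, $t\in T$, partition $\R^d$ up to a null set. We call $T$ a \emph{tiling by $\Omega$}, and write $\Tile(\Omega;\R^d)$ for the collection of all such $T$.

What do these sets $T$ look like? On the line they are all periodic, by Lagarias and Wang \cite{LW}. More generally, a set of bounded density that tiles $\R$ with a compactly supported function, at a non-zero level, is a finite union of arithmetic progressions \cite{LM,KL}. The \emph{periodic tiling conjecture} predicted that in any dimension at least one tiling by a given tile is periodic. Greenfeld and Tao \cite{GT24} refuted it in high dimensions, and a counterexample in dimension three has been announced in \cite{OAI}. The tiling problem in dimension three is also undecidable \cite{DL}.

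In $\Z^d$ a weaker form of order survives these examples: the indicator function of a tiling is a finite sum of singly-periodic functions \cite{KS,GT21}. This is the basis of the theory of tilings of $\Z^2$ \cite{BH,GT21}; see \cite{G} for a survey. Its proof applies the Frobenius map to a finite set, and has no direct meaning for a measurable tile. Accordingly, the known structure theorems in $\R^d$, $d\ge2$, rely on the geometry of the tile. They cover, for instance, cubes \cite{Keller}, topological disks \cite{Ken}, and certain polygons and three-dimensional polytopes \cite{K,GKRS}. De Dios Pont, Greb\'ik, Greenfeld and Madrid treated rational polygonal sets \cite{DGGM1} and then axis-parallel ones \cite{DGGM2}, leaving general measurable sets open even in the plane. In this paper we describe the tilings by an \emph{arbitrary} bounded measurable set, in \emph{every} dimension.

\subsection{Layered lattices}
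It is shown in \cite[Section 2]{DGGM1} that a tiling by a rational polygonal set arises from a subset of a lattice by sliding pieces along parallel lines. In higher dimensions one has to allow sliding on several levels.

\begin{definition}[Layered lattice]
A \emph{layered lattice} with ordered basis $(b_1,\dots,b_d)$ is a set of the form
$$
\Big\{\sum_{i=1}^d\big(n_i+\theta_i(n_{i+1},\dots,n_d)\big)b_i\colon (n_1,\dots,n_d)\in\Z^d\Big\},
$$
where $b_1,\dots,b_d$ is a basis of $\R^d$ and the $\theta_i\colon\Z^{d-i}\to\R$ are arbitrary functions (so $\theta_d$ is a constant).
\end{definition}

Every layered lattice is a tiling by the parallelepiped spanned by its basis. Our main result says that these obvious tilings account for the positions of the tiles in all other tilings.

\begin{theorem}[Structure of tilings by measurable sets]\label{thm:main}
Let $\Omega\subset\R^d$ be bounded and measurable. There are $N\in\N$ and a finite set $H\subset\R^d$ such that every $T\in\Tile(\Omega;\R^d)$ is contained in a union of $N$ layered lattices, each with a basis consisting of vectors of $H$.
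\end{theorem}

Consequently a translational tiling by one tile is never amorphous.

\begin{corollary}[Long-range order]\label{cor:bragg}
Let $\Omega\subset\R^d$ be a tile. There are $N\in\N$ and a finite set $\Xi\subset\R^d\setminus\{0\}$ with the following properties.
\begin{itemize}
\item[(i)] Every $T\in\Tile(\Omega;\R^d)$ is covered by $N$ sets of the form $\{x\colon\xi\cdot x\in\theta+\Z\}$, with $\xi\in\Xi$ and $\theta\in\R$.
\item[(ii)] For every finite subset $P$ of a tiling by $\Omega$, there is $\xi\in\Xi$ such that $\big|\sum_{t\in P}e^{2\pi i\xi\cdot t}\big|\ge |P|/2N$.
\item[(iii)] Every translation-invariant probability measure on $\Tile(\Omega;\R^d)$ has an eigenvalue in $\Xi$. In particular, none is weakly mixing.
\end{itemize}
\end{corollary}

For the unit cube, (i) follows from Keller's theorem \cite{Keller} that any two translation vectors differ by an integer in some coordinate. One cannot take $N=1$: the lattice cube tiling of $\R^3$ contains three mutually disjoint periodic families of columns, one parallel to each axis, and all these columns can be slid independently.

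We deduce Theorem~\ref{thm:main} from a result on tilings by functions. Let $I_h$ be the uniform probability measure on the segment from $0$ to $h$. The \emph{box spline} with directions $h_1,\dots,h_m$ is $B=I_{h_1}*\dots*I_{h_m}$, where the $h_j$ are non-zero and span the space. It has a bounded density, which we identify with $B$. The density is continuous if every direction is listed twice. Write $\delta_T=\sum_{t\in T}\delta_t$.

\begin{theorem}[Reduction to box splines]\label{thm:box}
Let $f\in L^1(\R^d)$ be real and compactly supported, with $\int f\ne0$, and let $M\in\N$. There are $N\in\N$ and a box spline $B$, with directions $h_1,\dots,h_m$, such that the following holds. If $T\subset\R^d$ has at most $M$ points in each unit ball and $f*\delta_T$ is almost everywhere constant, then:
\begin{itemize}
\item[(i)] $B*\delta_T$ is constant, and so
$$\supp\widehat{\delta_T}\subset\{0\}\cup\bigcup_{j=1}^m\big\{\xi\colon\xi\cdot h_j\in\Z\setminus\{0\}\big\};$$
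\item[(ii)] $T$ is covered by $N$ layered lattices with bases chosen from $h_1,\dots,h_m$.
\end{itemize}
\end{theorem}

Thus the sets of bounded density that tile, at a non-zero level, with \emph{some} compactly supported function are exactly those that do so with a box spline. This is a higher-dimensional counterpart of the theorem of \cite{LM,KL}. It applies in particular to multiple tilings by arbitrary polytopes.

One might hope to undo the sliding by choosing the tiling well. This works in the planar cases studied so far. A polygonal tile with integer vertices has a tiling inside $\Z^2$ \cite[Lemma 2.2]{DGGM1}, and an axis-parallel polygonal tile has a tiling that is a finite union of translated lattices \cite{DGGM2}. Our last result shows that both statements fail in high dimensions. By a \emph{polyhedral set} we mean a finite union of full-dimensional simplices.

\begin{theorem}[Sliding cannot be undone]\label{thm:example}
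For every sufficiently large $d$ there is a polyhedral tile $\Omega\subset\R^d$ with integer vertices such that no $T\in\Tile(\Omega;\R^d)$ is contained in a finitely generated subgroup of $\R^d$.
\end{theorem}

So no tiling by this tile lies in finitely many translated lattices. Nor does any have finite local complexity, since a tiling is connected by steps of bounded length, and finitely many such steps would generate $T-T$. Hence in Theorem~\ref{thm:main} layered lattices cannot be replaced by translated lattices, even if one asks for a single tiling. The tile in \cite{GT24}, by contrast, is designed to confine its tilings to a lattice.

\subsection{Outline of our arguments}
\begin{itemize}
\item[(1)] In Section~\ref{sec:annihilator}, a dimension count replaces a compactly supported annihilator of a discrete measure by a finitely supported one. The method of Kari and Szabados \cite{KS} then gives a product of difference operators. (For Delone sets that are assumed to have a finitely supported annihilator, see Herva and Kari \cite{HK}.) This provides periodicity in \emph{one} direction at a time.
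\item[(2)] To reach all $d$ directions we average along subspaces and repeat (1) in the quotient. The obstacle is that (1) needs finitely many weights, while the new weights are densities. In Section~\ref{sec:levels} we prove that only finitely many densities occur. This is the key step.
\item[(3)] In Section~\ref{sec:structure} we run this induction to obtain a box spline, and then use positivity to find the layered lattices.
\item[(4)] In Section~\ref{sec:example}, which is independent of the others, we prove Theorem~\ref{thm:example} by encoding a circle-valued puzzle as a tiling problem.
\end{itemize}

\subsection{Notation}
We write $\T=\R/\Z$, $\tau_h\mu=\delta_h*\mu$ and $\Delta_h=\delta_0-\delta_h$, so that $\partial_hI_h=\Delta_h$. Products of measures are convolutions. For a translation-bounded measure $\mu$, put $\spec\mu=\supp\widehat\mu$. Let
$$Z(h)=\{\xi\colon\xi\cdot h\in\Z\setminus\{0\}\}.$$
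The zero sets of $\widehat{I_h}$ and $\widehat{\Delta_h}$ are $Z(h)$ and $Z(h)\cup h^\perp$ respectively.

For a finite set $A\subset\R$ and $M\in\N$, let $\cM(A,M)$ consist of the measures $\sum_ia_i\delta_{t_i}$ with $a_i\in A$, where each open unit ball contains $t_i$ for at most $M$ indices $i$. This space is translation invariant and compact in the vague topology. A family of measures is \emph{bounded} if it lies in some $\cM(A,M)$. We say that $f$ \emph{annihilates} a family if $f*\mu=0$ for all its members $\mu$.

\section{From a continuous annihilator to a discrete one}\label{sec:annihilator}

The aim of this section is the following statement.

\begin{proposition}[Annihilation by differences]\label{prop:diff}
If a bounded family $\cM$ is annihilated by a non-zero real function $f\in C_c(\R^d)$, then it is annihilated by a product $\Delta_{b_1}*\dots*\Delta_{b_n}$ with all $b_i\ne0$.
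\end{proposition}

\subsection{A dimension count}
The next argument is in the spirit of Elek's construction of finitely supported kernels over amenable groups \cite{E}. The additional difficulty here is that $\cM$ may have uncountably many local patterns.

\begin{lemma}[Finitely supported annihilator]\label{lem:finite}
Under the hypothesis of Proposition~\ref{prop:diff}, $\cM$ is annihilated by a non-zero finitely supported measure.
\end{lemma}

\begin{proof}
We may assume that $\cM$ is translation invariant, and that $f$ is supported in $[-R,R]^d$ with $R\in\N$. For an integer $L>2R$ let
$$Q=[-L,L)^d,\qquad Q'=[-L+2R,L-2R)^d,\qquad \beta=|Q\setminus Q'|=O(L^{d-1}).$$
Fix $L$ so large that $(2L-1)^d>4\beta+1$.

Let $\rho$ be a linear combination of restrictions $\mu|_Q$, $\mu\in\cM$. Then $f*\rho$ vanishes on $Q'+[-R,R]^d$. If $\rho$ is supported in $Q'$, it follows that $f*\rho=0$ everywhere, and so $\rho=0$. Therefore
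\begin{equation}\label{eq:boundary}
\rho\text{ is determined by its restriction to }Q\setminus Q'.
\end{equation}

Regard $\T^d$ as a discrete group, and for $g\in\T^d$ let $\tilde g\in[0,1)^d$ be its lift. Call
$$\rho(\mu,g)=(\tau_{\tilde g}\mu)|_Q\qquad(\mu\in\cM,\ g\in\T^d)$$
a \emph{row}. Let $K_\mu\subset\T^d$ be the image of $\supp\mu\cap[-L-1,L)^d$, and choose $M'\ge1$ with $|K_\mu|\le M'$ for all $\mu$. The support of $\rho(\mu,g)$ projects into $K_\mu+g$.

For finite sets $\cP\subset\cM$ and $\Phi\subset\T^d$, let $r(\cP,\Phi)$ be the dimension of the span of the rows with $\mu\in\cP$ and $g\in\Phi$. Put $K_\cP=\bigcup_{\mu\in\cP}K_\mu$. Each point of $\T^d$ has $\beta$ lifts in $Q\setminus Q'$, so \eqref{eq:boundary} gives $r(\cP,\Phi)\le\beta|K_\cP+\Phi|$. Taking an ultrafilter limit along a F{\o}lner net in $\T^d$, we define
$$r(\cP)=\lim_\Phi\frac{r(\cP,\Phi)}{|\Phi|}\le\beta .$$
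Choose $\cP$ with $r(\cP)>\sup r-1/M'$. Then choose a finite non-empty $\Psi\subset\T^d$ with $|K_\cP-\Psi|\le2|\Psi|$. Let $S$ be the set of lifts of $\Psi$ to $[-L,L-1)^d$, so that $|S|=(2L-1)^d|\Psi|$.

We claim that the restrictions $\mu|_S$, $\mu\in\cM$, do not span $\R^S$. Otherwise they already do so for $\mu$ in a finite set $\cP'\supset\cP$. Choose $\Phi$ with
$$r(\cP,\Phi)\le2\beta|\Phi|,\qquad r(\cP',\Phi)-r(\cP,\Phi)\le|\Phi|/M'.$$
Among the rows indexed by $\cP\times\Phi$ select a basis of their span. Extend it, by further rows, to a basis for the span of the rows indexed by $\cP'\times\Phi$.

For every $g\in\Phi$ we have $S+\tilde g\subset Q$, and the restrictions to $S+\tilde g$ of the rows $\rho(\mu,g)$, $\mu\in\cP'$, span $\R^{S+\tilde g}$. Hence the supports of at least $|S|$ basis rows meet $S+\tilde g$. On the other hand, the support of $\rho(\mu,g')$ can meet $S+\tilde g$ only if $g\in g'+K_\mu-\Psi$. This allows at most $2|\Psi|$ values of $g$ when $\mu\in\cP$, and at most $M'|\Psi|$ values in general. Counting in two ways,
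$$|S||\Phi|\le2\beta|\Phi|\cdot2|\Psi|+\frac{|\Phi|}{M'}\cdot M'|\Psi|,$$
which contradicts the choice of $L$.

So there is a non-zero vector $(c_s)_{s\in S}$ with $\sum_sc_s\mu(\{s\})=0$ for all $\mu\in\cM$. By translation invariance, $\sum_sc_s\delta_{-s}$ annihilates $\cM$.
\end{proof}

\subsection{Dilation}
The second half of the next proof is the dilation argument of \cite{KS}. We include it because we need it uniformly over a family with real weights.

\begin{proof}[Proof of Proposition~\ref{prop:diff}]
Identify each $\mu\in\cM$ with the function $x\mapsto\mu(\{x\})$. These functions take values in a fixed finite set. If $\alpha_1,\dots,\alpha_n$ is a basis of the additive group generated by this set, then $\mu=\sum_i\alpha_i\mu_i$ with the $\mu_i$ integer-valued and uniformly bounded. It suffices to annihilate all the $\mu_i$.

The vectors $(\sigma\alpha_1,\dots,\sigma\alpha_n)$, $\sigma\in\operatorname{Aut}(\C)$, span $\C^n$. Indeed, their span is invariant under $\operatorname{Aut}(\C)$, hence defined over $\Q$, and the $\alpha_i$ satisfy no rational linear relation. So there are automorphisms $\sigma_1,\dots,\sigma_n$ such that each $\mu_i$ is a linear combination of the $\sigma_k\circ\mu$. If $\nu_0$ is given by Lemma~\ref{lem:finite}, then $\prod_k(\sigma_k\circ\nu_0)$ is non-zero and annihilates every $\mu_i$. Applying a suitable $\Q$-linear map $\C\to\Q$ to its coefficients and clearing denominators, we get an annihilator $\nu=\sum_{s\in S}c_s\delta_s$, with $S$ finite and non-empty and the $c_s$ non-zero integers.

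Let $\nu^{(r)}=\sum_sc_s\delta_{rs}$, and let $C$ be an integer bounding all the quantities $\sum_s|c_s|\cdot\sup|\mu_i|$. For a prime $p>C$ we have $\nu^{(p)}\equiv\nu^{*p}\pmod p$. Thus $\nu^{(p)}*\mu_i$ is divisible by $p$ and bounded by $C$, so it vanishes. By iteration, $\nu^{(1+kq)}*\mu_i=0$ for $q=C!$ and all $k\ge0$.

Fix $s_0\in S$ and put $b_s=q(s-s_0)$. We have shown that $\sum_sc_s\tau_s(\tau_{b_s})^k\mu_i=0$ for all $k\ge0$. Hence $\sum_sc_s\tau_sP(\tau_{b_s})\mu_i=0$ for every polynomial $P$ whose coefficients are linear combinations of translations. Taking $P(X)=\prod_{s\ne s_0}(X-\tau_{b_s})$ leaves only the term $s=s_0$, and shows that $\prod_{s\ne s_0}\Delta_{b_s}$ annihilates every $\mu_i$.
\end{proof}

\section{Finiteness of the set of levels}\label{sec:levels}

An integer combination of translates of a set takes integer values. A box spline takes a continuum of values, so the following is not obvious.

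\begin{proposition}[Finitely many levels]\label{prop:levels}
Let $B$ be a continuous box spline on $\R^k$ and let $\cM$ be a bounded family. There are only finitely many $w\in\R$ such that $B*\mu\equiv w$ for some $\mu\in\cM$.
\end{proposition}

\subsection{Sparse periodic decompositions}
The ergodic theorem splits a function annihilated by differences into periodic pieces, but these may have much larger supports than the function itself. We need pieces that stay sparse. Let $\phi(s)=\1_{s\ne0}+|s|$. For a real function $u$ on a measure space, put $\|u\|=\int\phi(u)$. This quantity is countably subadditive.

\begin{lemma}[Sparse decomposition]\label{lem:sparse}
Let $S_1,\dots,S_m$ be commuting invertible measure-preserving transformations of a $\sigma$-finite measure space $(Y,\lambda)$, acting on functions by composition. If $\|u\|<\infty$ and $\prod_j(1-S_j)u=0$, then
$$u=\sum_{j=1}^mu_j,\qquad S_ju_j=u_j,\qquad\sum_{j=1}^m\|u_j\|\le C_m\|u\|,$$
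where $C_m$ depends only on $m$.
\end{lemma}

The proof uses local corrections, an idea borrowed from the theory of coboundary expansion and product codes \cite{KKL,KP}.

\begin{proof}
We use induction on $m$. For $m=0$ the hypothesis reads $u=0$. For $m\ge1$ it suffices to find $g=\sum_jg_j$, with $S_jg_j=g_j$, such that
\begin{equation}\label{eq:step}
\sum_j\|g_j\|\le C_m'\|u\|,\qquad\|u-g\|\le(1-2^{-m-1})\|u\|.
\end{equation}
Indeed, $u-g$ satisfies the same equation as $u$, so we can iterate and sum the resulting series.

For $J\subset[m]=\{1,\dots,m\}$, let $P_J$ be the orthogonal projection of $L^2$ onto the functions invariant under all $S_j$, $j\in J$. By the mean ergodic theorem it is the limit of the averages of $\prod_{j\in J}S_j^{n_j}$ over large cubes. It extends to a positive contraction of $L^1$, and $P_JP_K=P_{J\cup K}$. For functions in $L^1$, the averages converge in $L^1(E)$ whenever $\lambda(E)<\infty$.

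Put $\omega=\phi(u)$, $a_J=P_J\omega$ and $L=2^{m+2}$. Define
$$E_J=\{a_J\ge L^{-m}\ \text{ and }\ a_J\ge La_{J'}\text{ for all }J'\supsetneq J\}.$$
This set is invariant under $S_j$ for $j\in J$, and has measure at most $L^m\|u\|$. If $u(y)\ne0$ then $a_\emptyset(y)\ge1$, so $y\in E_J$ for any $J$ maximizing $L^{|J|}a_J(y)$. We can therefore fix $J$ such that $E=E_J$ satisfies $\int_E\omega\ge2^{-m}\|u\|$. Note that $\prod_j(1-S_j^{n_j})u=0$ for all positive integers $n_j$.

Suppose first that $J=[m]$, and take $g=\1_Eu$. Averaging over the $n_j$ gives $\prod_j(1-P_{\{j\}})g=0$. So $g=\sum_jg_j$, where
$$g_j=P_{\{j\}}\prod_{i<j}(1-P_{\{i\}})g .$$
Each $g_j$ is supported in $E$ and has $L^1$ norm at most $2^m\|u\|$. This gives \eqref{eq:step}.

Now suppose that $K=[m]\setminus J$ is non-empty. For positive integers $(n_k)_{k\in K}$, let
$$g=\1_E\prod_{k\in K}(1-S_k^{n_k})u .$$
Then $\prod_{j\in J}(1-S_j)g=0$, and
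$$\int_E\phi(u-g)\le\sum_{\emptyset\ne K'\subset K}\int_E\prod_{k\in K'}S_k^{n_k}\omega .$$
By the invariance of $E$, the average of the right-hand side over large cubes tends to
$$\sum_{\emptyset\ne K'\subset K}\int_Ea_{J\cup K'}\le\frac{2^m}{L}\int_Ea_J=\frac14\int_E\omega .$$
So for some choice of the $n_k$ we have $\|u-g\|\le\|u\|-\frac12\int_E\omega$, and in particular $\|g\|\le2\|u\|$. Since $|J|<m$, the induction hypothesis applies to $g$ and yields \eqref{eq:step}.
\end{proof}

\subsection{Relations between flats}
We now show that the equation $B*\mu\equiv w$ follows, near a suitable point, from a bounded number of elementary identities.

\begin{proof}[Proof of Proposition~\ref{prop:levels}]
The case $k=0$ is trivial, so let $k\ge1$. We may take $\cM=\cM(A,M)$. Let $h_1,\dots,h_m$ be the directions of $B$, and let $\Gamma$ be the group they generate. Throughout, $C$ denotes constants depending only on $B$, $A$ and $M$.

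Let $\cV_i$ be the set of $i$-dimensional subspaces spanned by some of the $h_j$. For $V\in\cV_i$, a \emph{$V$-flat} is a translate $F$ of $V$, and $[F]$ denotes its $i$-dimensional volume measure. If $h_j\notin V$, put
$$\rho(F,j)=\sum_{n\in\Z}[F+nh_j]-\frac{1}{\dist(h_j,V)}[F+\R h_j].$$
Since $I_{h_j}*\rho(F,j)=0$, we have
\begin{equation}\label{eq:relation}
B*\rho(F,j)=0 .
\end{equation}

\emph{Step 1: a stationary model.} Fix a level $w$ that occurs. The set $X=\{\mu\in\cM\colon B*\mu\equiv w\}$ is non-empty, compact and translation invariant, so it carries an invariant probability measure. We write $\mathbb E$ for its expectation. For $V\in\cV_i$, let
$$Y_V=\{\mu\in X\colon\supp\mu\text{ meets }V+\Gamma\}.$$
On the $V$-invariant Borel subsets of $Y_V$ define the Palm measure
$$\lambda_V(E)=\mathbb E\,\#\{z\in Q_V\colon\tau_{-z}\mu\in E\},$$
where $Q_V$ is a half-open unit cube in $V^\perp$. It is $\sigma$-finite and invariant under $\Gamma$. Almost every orbit avoids a given $\lambda_V$-null set.

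Let $u$ be a $V$-invariant Borel function on $Y_V$, extended by zero to $X$. For $F=z+V$ put $u(\mu;F)=u(\tau_{-z}\mu)$, and define the random sum
$$[u]=\sum_Fu(\mu;F)[F].$$
Only flats that meet the countable set $\supp\mu+\Gamma$ contribute, so there are no measurability issues. By stationarity, for every bounded set $W$ there is a constant $C_W$ with
\begin{equation}\label{eq:campbell}
\mathbb E\sum_{F\cap W\ne\emptyset}\phi(u(\mu;F))\le C_W\|u\|,
\end{equation}
where $\|u\|$ is computed with respect to $\lambda_V$. In particular $[u]$ is almost surely a locally finite sum when $\|u\|<\infty$.

\emph{Step 2: raising the dimension.} For $i=0,\dots,k$ we construct functions $u_V$, $V\in\cV_i$, such that $\|u_V\|\le C$ and, almost surely,
\begin{equation}\label{eq:stage}
\sum_{V\in\cV_i}B*[u_V]\equiv w .
\end{equation}
For $i=0$ take $u_{\{0\}}(\mu)=\mu(\{0\})$, so that $[u_{\{0\}}]=\mu$.

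Suppose that \eqref{eq:stage} holds with $i<k$, and fix $V\in\cV_i$. Apply $\prod_{j\colon h_j\notin V}\partial_{h_j}$ to \eqref{eq:stage}. This kills the constant. It also kills the term of every other subspace in $\cV_i$, since such a subspace contains some $h_j\notin V$. The factors $I_{h_j}$ with $h_j\in V$ act trivially on $[u_V]$, so we are left with
$$\prod_{j\colon h_j\notin V}\Delta_{h_j}*[u_V]=0 .$$
By Lemma~\ref{lem:sparse} on $(Y_V,\lambda_V)$, we have $u_V=\sum_{j\colon h_j\notin V}u_{V,j}$, where $u_{V,j}$ is invariant under $\tau_{h_j}$ and $\|u_{V,j}\|\le C$.

For $V'\in\cV_{i+1}$ define $u_{V'}$ by
$$u_{V'}(\mu;F')=\sum_{(V,j)}\frac1{\dist(h_j,V)}\sum_{F\subset F'\ \mathrm{mod}\ h_j}u_{V,j}(\mu;F).$$
Here $(V,j)$ runs over the pairs with $V\in\cV_i$ and $V+\R h_j=V'$, and $F$ runs over the $V$-flats in $F'$ modulo translation by $\Z h_j$. If $F'$ meets a set $W$, each such $F$ has a representative that meets $W+[0,1]h_j$. Hence \eqref{eq:campbell} shows that these sums are almost surely finite and that $\|u_{V'}\|\le C$. By construction,
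\begin{equation}\label{eq:telescope}
\sum_{V\in\cV_i}[u_V]-\sum_{V'\in\cV_{i+1}}[u_{V'}]=\sum_{V\in\cV_i}\ \sum_{j\colon h_j\notin V}\ \sum_{F\ \mathrm{mod}\ h_j}u_{V,j}(\mu;F)\,\rho(F,j).
\end{equation}
Together with \eqref{eq:relation}, this gives \eqref{eq:stage} for $i+1$.

\emph{Step 3: a bounded certificate.} For $i=k$, \eqref{eq:stage} says that $[u_{\R^k}]=w[\R^k]$. Summing \eqref{eq:telescope} over $i$ therefore expresses $\mu-w[\R^k]$, as a formal sum of flats, in terms of the $\rho(F,j)$.

Let $W=-\supp B$. Delete from all these sums the flats that miss $W$, and denote the results by $\mu_W$ and $\rho_W(F,j)$. We have $\rho_W(F,j)=0$ unless $F+\R h_j$ meets $W$. By \eqref{eq:campbell}, the expected number of surviving terms is at most $C$. So for some $\mu\in X$ and some $n\le C$,
\begin{equation}\label{eq:certificate}
\mu_W-w[\R^k]\in\operatorname{span}\{\rho_W(F_1,j_1),\dots,\rho_W(F_n,j_n)\}.
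\end{equation}
Each of the vectors $\mu_W$ and $\rho_W(F_l,j_l)$ has at most $C$ non-zero coefficients, and these lie in a fixed finite set. Up to renaming the flats other than $\R^k$, there are thus finitely many possible lists of such vectors.

Finally, the list determines $w$. Indeed, by \eqref{eq:relation} the linear functional $[F]\mapsto(B*[F])(0)$ vanishes on the span in \eqref{eq:certificate}, and it equals $1$ on $[\R^k]$. So $[\R^k]$ is not in that span, and \eqref{eq:certificate} holds for at most one $w$.
\end{proof}

\section{Structure of tilings by a measurable tile}\label{sec:structure}

\subsection{Constructing the box spline}
We first record an elementary case of spectral synthesis.

\begin{lemma}[Synthesis]\label{lem:synthesis}
Let $\mu$ be a translation-bounded measure, and let each of $\kappa_1,\dots,\kappa_n$ be of the form $\Delta_h$ or $I_h$. Then $\kappa_1*\dots*\kappa_n*\mu=0$ if and only if $\spec\mu\subset\bigcup_i\{\widehat{\kappa_i}=0\}$.
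\end{lemma}

\begin{proof}
Necessity is clear. Conversely, $\widehat\mu$ is tempered and so has finite order. It is therefore killed by a high enough power of any smooth function vanishing on its support \cite[Theorem 2.3.3]{Ho}. Thus a power of $\kappa_1*\dots*\kappa_n$ annihilates $\mu$.

It remains to remove repeated factors. Let $\sigma$ be translation bounded. If $\Delta_h*\Delta_h*\sigma=0$, then $n\Delta_h*\sigma=\Delta_{nh}*\sigma$ is bounded in $n$, so $\Delta_h*\sigma=0$. If $I_h*I_h*\sigma=0$, differentiating twice and using the previous case gives $\Delta_h*\sigma=0$. Then $I_h*\sigma$ is invariant along $\R h$, and so equals $I_h*I_h*\sigma=0$.
\end{proof}

\begin{proposition}[Annihilation by a box spline]\label{prop:spline}
If a bounded family $\cM$ is annihilated by a real function $f\in C_c(\R^d)$ with $\int f\ne0$, then it is annihilated by a box spline.
\end{proposition}

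\begin{proof}
We show by induction on $k=0,\dots,d$ that there are a finite set $H\subset\R^d\setminus\{0\}$ and a finite family $\cV$ of $k$-dimensional subspaces with
\begin{equation}\label{eq:spec}
\spec\mu\subset\bigcup_{h\in H}Z(h)\ \cup\bigcup_{V\in\cV}V^\perp\qquad\text{for all }\mu\in\cM .
\end{equation}
The case $k=d$ suffices. Indeed, $0\notin\spec\mu$ because $\widehat f(0)\ne0$, so Lemma~\ref{lem:synthesis} shows that $\prod_{h\in H}I_h$ annihilates $\cM$; we may enlarge $H$ so that it spans $\R^d$. The case $k=0$ is trivial.

Assume \eqref{eq:spec} for some $k<d$. Enlarge $H$ so that $H\cap V$ spans $V$ for every $V\in\cV$. Fix $V\in\cV$, and for every other $V'\in\cV$ choose $a_{V'}\in V'\setminus V$. Let
$$D=\prod_{h\in H\setminus V}\Delta_h*\prod_{V'\ne V}\Delta_{a_{V'}},\qquad B_V=\prod_{h\in H\cap V}I_h*I_h .$$
Then $B_V$ is a continuous box spline on $V$. By Lemma~\ref{lem:synthesis}, $\Delta_a*B_V*D*\mu=0$ for all $a\in V$. That is, the measure $\sigma=B_V*D*\mu$ is $V$-invariant.

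For $z\in V^\perp$, let $\mu_z$ be the restriction of $D*\mu$ to $z+V$, viewed as a measure on $V$. As $\mu$ and $z$ vary, the $\mu_z$ form a bounded family. The invariance of $\sigma$ means that $B_V*\mu_z$ is a constant $w(z)$, and that $\sigma$ is the product of Lebesgue measure on $V$ with
$$\bar\mu=\sum_{z\in V^\perp}w(z)\delta_z .$$
By Proposition~\ref{prop:levels}, the numbers $w(z)$ lie in a finite set independent of $\mu$. If $w(z)\ne0$, then $D*\mu$ has an atom in $z-\supp B_V$. Hence the measures $\bar\mu$ form a bounded family on $V^\perp$.

Since $f*\sigma=0$, this family is annihilated by $\bar f(z)=\int_Vf(z+v)\,dv$. This function is non-zero, because $\int\bar f=\int f$. Proposition~\ref{prop:diff} now gives a product $D'$ of differences along non-zero vectors of $V^\perp$ such that
$$D'*D*B_V*\mu=0\qquad\text{for all }\mu\in\cM .$$

Let $H_V$ be the set of vectors occurring in $D$ and $D'$. None of them lies in $V$. As $\widehat{B_V}=1$ on $V^\perp$, we obtain
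$$\spec\mu\cap V^\perp\subset\bigcup_{b\in H_V}\big(Z(b)\cup(V+\R b)^\perp\big).$$
Doing this for every $V\in\cV$ gives \eqref{eq:spec} for $k+1$.
\end{proof}

\subsection{Finding the layers}
The covering statement is proved for positive measures, since this class is closed under averaging.

\begin{lemma}[Heavy atoms are layered]\label{lem:atoms}
Let $B$ be a box spline on $\R^d$ with directions $h_1,\dots,h_m$, and let $\varepsilon>0$. There is $N$ with the following property. If $\mu$ is a positive Radon measure and $B*\mu$ is a constant $w\le1$, then $\{x\colon\mu(\{x\})\ge\varepsilon\}$ is covered by $N$ layered lattices with bases chosen from $h_1,\dots,h_m$.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. For compact $U$ we have $\mu(U)\le|U+\supp B|$, so all these measures are uniformly translation bounded.

Differentiating $B*\mu=w$ gives $\prod_j\Delta_{h_j}*\mu=0$. With $A_{j,n}=\frac1n\sum_{i=1}^n\tau_{ih_j}$, it follows that $\prod_j(1-A_{j,n})\mu=0$. Expanding the product,
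$$\mu\le\sum_{\emptyset\ne J\subset[m]}\ \prod_{j\in J}A_{j,n}\,\mu .$$
Pass to vague limits along a subsequence. We get $\mu\le\sum_J\mu_J$, where each $\mu_J$ is positive, satisfies $B*\mu_J=w$, and has period $h_j$ for all $j\in J$. An atom of $\mu$ of mass at least $\varepsilon$ has mass at least $2^{-m}\varepsilon$ for some $\mu_J$. So, after decreasing $\varepsilon$, we may assume that $\mu$ has period $h=h_j$ for some $j$.

Let $\pi$ be the orthogonal projection onto $h^\perp$. For $E\subset h^\perp$ put $\bar\mu(E)=\mu(E+[0,1)h)/|h|$. Then $I_h*\mu$ is the product of $\bar\mu$ with Lebesgue measure on $\R h$. Hence $\bar B*\bar\mu=w$, where $\bar B$ is the box spline whose directions are the non-zero vectors $\pi h_i$.

The atoms of $\mu$ of mass at least $\varepsilon$ project to atoms of $\bar\mu$ of mass at least $\varepsilon/|h|$. By induction, these projections are covered by boundedly many layered lattices in $h^\perp$, with bases of the form $(\pi h_{i_2},\dots,\pi h_{i_d})$. On each line parallel to $h$, the atoms of mass at least $\varepsilon$ form boundedly many cosets of $\Z h$, by translation boundedness. Choosing one coset of $\Z h$ above each point of such a layered lattice produces a layered lattice with basis $(h,h_{i_2},\dots,h_{i_d})$. The lemma follows.
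\end{proof}

\subsection{} We can now prove the structure theorems.

\begin{proof}[Proof of Theorems~\ref{thm:box} and~\ref{thm:main}]
Convolving with a bump function, we may assume that $f$ is continuous. The measures $\Delta_x*\delta_T$, with $x\in\R^d$ and $T$ as in Theorem~\ref{thm:box}, form a bounded family annihilated by $f$. By Proposition~\ref{prop:spline} it is annihilated by a box spline $B$, which we may take to be continuous. So $B*\delta_T$ is translation invariant, which proves (i). Its value is bounded in terms of $B$ and $M$, so (ii) follows from Lemma~\ref{lem:atoms} applied to a fixed multiple of $\delta_T$.

If $\Omega$ is a tile, comparing volumes bounds the number of points of any tiling in a unit ball. Theorem~\ref{thm:main} is thus the case $f=\1_\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bragg}]
A layered lattice lies in $\{x\colon\xi\cdot x\in\theta_d+\Z\}$, where $\xi$ is the last vector of the dual basis. This proves (i). We take $\Xi$ to consist of the multiples $k\xi$, $1\le k<2N$, of the finitely many vectors $\xi$ that arise.

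One of the $N$ families, say $\{\xi\cdot x\in\theta+\Z\}$, contains at least $|P|/N$ points of $P$. The Fej\'er kernel $K(s)=\sum_{|k|<2N}(1-\frac{|k|}{2N})e^{2\pi iks}$ is non-negative and $K(0)=2N$. Hence $\sum_{t\in P}K(\xi\cdot t-\theta)\ge2|P|$. The term $k=0$ contributes $|P|$, and the other coefficients sum to $2N-1$. This gives (ii).

For (iii), the mean ergodic theorem shows that $R^{-d}\sum_{t\in T\cap[0,R)^d}e^{2\pi i\xi\cdot t}$ converges in $L^2$ to a function $g_\xi(T)$, which satisfies $g_\xi(T+x)=e^{2\pi i\xi\cdot x}g_\xi(T)$. Every tiling has density $1/|\Omega|$, so (ii) implies $\sum_{\xi\in\Xi}|g_\xi|\ge1/(2N|\Omega|)$ almost everywhere. Thus some $g_\xi$ is non-zero.
\end{proof}

\section{An integer tile that forces unbounded denominators}\label{sec:example}

We follow the strategy of \cite{GT24}: we design a $2$-adic puzzle, express it by tiling equations, and merge the equations into one tile. Here the entries of the puzzle lie in the circle and record how far pieces of the tiling have slid. The rules force these entries to have arbitrarily large finite orders.

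\subsection{A circle-valued puzzle}
Write $z=(x,y)\in\Z^2$, and consider the twelve linear forms
$$x+jy\quad(0\le j<8),\qquad 2jx+y\quad(0\le j<4).$$
Congruence modulo $2$ divides them into three \emph{families}, those of $x$, $y$ and $x+y$. Congruence modulo $4$ divides each family into two \emph{pairs}. Two forms from different pairs of one family have determinant $\pm2$ or $\pm6$. We impose the following rule on a tuple $(a_L)\in\T^{12}$ indexed by the forms.

\begin{itemize}
\item[(R)] There is an \emph{exceptional} family such that the eight entries outside it have a common value $c$. Both entries in one of its pairs satisfy $2a=c$, and some entry in its other pair satisfies $4a=c$.
\end{itemize}

A \emph{solution} is a tuple of functions $a_L\colon\Z^2\to\T$ such that $a_L(z)$ depends only on $L(z)$, and (R) holds at every $z$. It has \emph{depth $k$} if $a_L(z)$ has order $2^k$ whenever $L(z)$ is odd.

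There is a solution of depth $1$. Put $a_L(z)=2^{-1-r}$ when $L(z)$ is exactly divisible by $2^r$, and $a_L(z)=0$ when $L(z)=0$. The rule is trivial at $z=0$. Otherwise write $z=2^rz'$ with $z'\notin2\Z^2$. At $z'$, two families are odd, and the pairs of the third take the values $\{2,6\}$ and $\{0,4\}$ modulo $8$. So (R) holds with $c=2^{-1-r}$.

\begin{lemma}[Unbounded orders]\label{lem:puzzle}
A solution of depth $1$ takes values of order $2^k$ for every $k\ge1$.
\end{lemma}

\begin{proof}
Let $a$ be a solution of depth $k\ge1$, and consider the solution $b(z)=a(6z)$. It suffices to show that a translate of $b$ has depth $k+1$. Call $L$ \emph{bad at $z$} if $b_L(z)$ does not have order $2^{k+1}$.

\emph{Claim 1. Let $L,L'$ belong to different pairs of one family. If $L$ is bad at $z$ and $L'$ is bad at $z'$, then $L(z)\equiv L'(z')\pmod2$.}

Suppose not. Since the determinant divides $6$, there is $z''\in\Z^2$ with $L(z'')=6L(z)$ and $L'(z'')=6L'(z')$. These values differ by $2$ modulo $4$, so $z''\notin2\Z^2$. The other two families are therefore odd at $z''$, and their entries in $a(z'')$ have order $2^k$. At least one of these families is not exceptional, so $c$ has order $2^k$. The exceptional family then has a pair of entries of order $2^{k+1}$, and it must be the family of $L$. Hence one of $a_L(z'')=b_L(z)$ and $a_{L'}(z'')=b_{L'}(z')$ has order $2^{k+1}$, a contradiction.

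\emph{Claim 2. At every $z$, some family has a bad form in both of its pairs.}

Otherwise every family has a pair with both entries of order $2^{k+1}$. In the rule for $b(z)$, the value $c$ then has order $2^{k+1}$. So each pair of the exceptional family contains an entry of larger order, a contradiction.

Call a family \emph{active} if at some point it has a bad form in both pairs. By Claim 1, an active family has a residue $r$ such that $L(z)\equiv r\pmod2$ whenever one of its forms $L$ is bad at $z$. By Claim 2, the lines $\{L\equiv r\}$ of the active families cover $(\Z/2\Z)^2$. Two non-parallel lines cover only three points of this plane, and so do three pairwise non-parallel lines with no common point. Hence all three families are active, and their lines meet at a point $z^*$. The solution $z\mapsto b(z+z^*)$ has depth $k+1$.
\end{proof}

\subsection{Encoding the puzzle}
A \emph{tiling equation} for an unknown function $g\colon\Z^4\to\T^n$ is a requirement of the form
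\begin{equation}\label{eq:tilingeq}
\bigsqcup_{v\in S}\big(E_v+g(p+v)\big)=\T^n\quad\text{up to null sets, for all }p\in\Z^4,
\end{equation}
where $S\subset\Z^4$ is finite and the $E_v\subset\T^n$ are rational polyhedral sets. For example, let $\ell$ be a non-zero integer linear form, let $v\ne0$ and let $c\in\Q/\Z$. Then
\begin{equation}\label{eq:linear}
\ell(g(p+v))=\ell(g(p))+c
\end{equation}
is a tiling equation, with $S=\{0,v\}$, $E_0=\ell^{-1}(c+[0,\frac12))$ and $E_v=\ell^{-1}([\frac12,1))$.

\begin{lemma}[Encoding]\label{lem:encode}
For all large $n$ there is a finite system of tiling equations that has a solution, and such that the values of any solution generate a subgroup of $\T^n$ that is not finitely generated.
\end{lemma}

\begin{proof}
Consider the following condition on $U=(u_0,u_1,u_2,(a_L))\in\T^{15}$.
\begin{itemize}
\item[(C)] Rule (R) holds. Moreover $a_L=\frac12$ for all $L$ in the family of $x$ unless $u_1=u_0$, for all $L$ in the family of $y$ unless $u_2=u_0$, and for all $L$ in the family of $x+y$ unless $u_1=u_2$.
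\end{itemize}
This is built from linear equations using only ``and'' and ``or''. So it is a finite conjunction of \emph{clauses}
$$\ell_1(U)=c_1\quad\text{or}\quad\cdots\quad\text{or}\quad\ell_k(U)=c_k,$$
with integer linear forms $\ell_i$ and $c_i\in\{0,\frac12\}$.

The coordinates of $g$ are a block $g_*=(g_0,g_1,g_2,(g_L))\in\T^{15}$, a block $q\in\T^k$ for each clause, and any number of unconstrained coordinates. Write $p=(z,s,s')$, and let $e_1,\dots,e_4$ be the standard basis of $\Z^4$. We impose the following for all $p$.
\begin{itemize}
\item[(a)] Each $g_L$ is invariant under a generator of $\ker L\subset\Z^2\times\{0\}$.
\item[(b)] For $i=0,1,2$, the function $g_i$ has period $2e_3$, and $2g_i(p+e_3)=2g_i(p)+\frac12$. In addition $g_0$ has periods $e_1,e_2$; $g_1$ has periods $e_1+e_3,e_2$; and $g_2$ has periods $e_1,e_2+e_3$.
\item[(c)] For each clause and each $i\le k$,
$$(q_i-\ell_i(g_*))(p+e_3)=(q_i-\ell_i(g_*))(p)+\tfrac12-c_i .$$
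\item[(d)] For each clause, the $2^k$ cubes $q(p+\epsilon e_3+je_4)+[0,\frac12)^k$, with $\epsilon\in\{0,1\}$ and $0\le j<2^{k-1}$, partition $\T^k$.
\end{itemize}
Conditions (a)--(c) have the form \eqref{eq:linear}, and (d) has the form \eqref{eq:tilingeq}.

Let $g$ be a solution, and put $U(z)=g_*(z,1,0)-g_*(z,0,0)$. Two cubes of side $\frac12$ in $\T^k$ are disjoint only if their positions differ by $\frac12$ in some coordinate. (This is Keller's condition, used as a logical ``or''.) So (c) and (d) imply that $U(z)$ satisfies every clause, and hence (C).

By (b), each $u_i(z)$ is $\pm\frac14$, the function $u_0$ is constant, $u_1(z)=(-1)^xu_1(0)$ and $u_2(z)=(-1)^yu_2(0)$. After a translation in $z$ we may assume that $u_0=u_1(0)=u_2(0)$. Then (a) and (C) say that $(a_L)$ is a solution of the puzzle of depth $1$. By Lemma~\ref{lem:puzzle}, the group generated by the values of $g$ has a quotient with infinite torsion. So it is not finitely generated.

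It remains to construct a solution. Let $(a_L)$ be the solution of depth $1$ given above, and let $\overline s\in\{0,1\}$ denote the parity of $s$. Set
$$g_0=\tfrac14\,\overline s,\qquad g_1=\tfrac14\,\overline{x+s},\qquad g_2=\tfrac14\,\overline{y+s},\qquad g_L=\overline s\,a_L(z).$$
Then (a) and (b) hold, and $g_*(p+e_3)-g_*(p)=(-1)^sU(z)$, where $U(z)$ satisfies (C). For each clause and each $z$, choose $i_0$ with $\ell_{i_0}(U(z))=c_{i_0}$. Let $s'\mapsto\omega(z,s')$ list periodically the $2^{k-1}$ points of $\{0,\frac12\}^k$ whose $i_0$-th coordinate is zero. Define
$$q_i(p)=\ell_i(g_*(p))+s(\tfrac12-c_i)+\omega_i(z,s').$$
Then (c) holds. For fixed $\epsilon$, the cubes in (d) fill a slab of width $\frac12$ in the $i_0$-th coordinate. The two slabs differ by $(-1)^sc_{i_0}+\frac12-c_{i_0}=\frac12$ in that coordinate. So (d) holds as well.
\end{proof}

\subsection{Assembling the tile}

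\begin{lemma}[One tile for a system]\label{lem:assemble}
For any finite system of tiling equations there is a rational polyhedral set $\Omega\subset\R^4\times\R^n$ whose tilings are exactly the translates of the sets
$$T_g=\{(p,t)\in\Z^4\times\R^n\colon t\equiv g(p)\ (\mathrm{mod}\ \Z^n)\},$$
where $g$ solves the system.
\end{lemma}

\begin{proof}
We first describe how to \emph{add keys}. Let $\Sigma_0\subset\R^a\times\T^b$ be a rational polyhedral set. Suppose that it contains $O\times\T^b$ for a small ball $O$, and misses $(O+v_i)\times\T^b$ for some distinct vectors $v_i\in\Z^a$. Choose disjoint closed rational simplices $K_i\subset O$, each with a \emph{special} facet parallel to no other facet of $\Sigma_0$ or of these simplices. Form $\Sigma$ by moving each $K_i\times\T^b$ to $(K_i+v_i)\times\T^b$. This leaves a cavity and creates a key. We claim that
\begin{equation}\label{eq:key}
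\text{if $T$ is a tiling by $\Sigma$ and $t\in T$, then $T$ meets each $t-v_i+\T^b$.}
\end{equation}
Indeed, take a generic point on the special facet of the $i$-th cavity of $\Sigma+t$. The tile that fills the cavity near this point has a facet there, with the same outer normal as $K_i$. This can only be a facet of its $i$-th key. The interior of that key is connected and cannot cross the wall of the cavity. So the key lies in the cavity, and being a translate of it, coincides with it. This proves \eqref{eq:key}.

Now choose disjoint small rational cubes $C_i\subset(0,1)^4$, one for each equation $(E_{i,v})_{v\in S_i}$ of the system. Let
$$\Sigma_0=\Big(\big([0,1)^4\setminus\textstyle\bigcup_iC_i\big)\times\T^n\Big)\ \cup\ \bigcup_i\bigcup_{v\in S_i}(C_i-v)\times E_{i,v}.$$
Add keys for the vectors $\pm e_1,\dots,\pm e_4$, with $O$ in the part of $(0,1)^4$ outside the $C_i$. This gives $\Sigma\subset\R^4\times\T^n$. Looking above the cubes $C_i+p$, we see that the graph of $g\colon\Z^4\to\T^n$ is a tiling by $\Sigma$ exactly when $g$ solves the system.

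By \eqref{eq:key}, every tiling by $\Sigma$ contains a translate of some graph. It contains no other point. For if the cubes and keys are small, then $\Sigma\supset D\times\T^n$ with $D\subset[0,1)^4$ and $|D|>\frac12$, and every translate of $D$ meets $D+\Z^4$ in positive measure.

Finally, lift $\Sigma$ to a subset of $\R^4\times[0,1)^n$. Add keys, now with $b=0$, for the standard basis vectors of $\R^n$ and their negatives, and call the result $\Omega$. By \eqref{eq:key}, every tiling by $\Omega$ is $\Z^n$-invariant. The $\Z^n$-periodization of $\1_\Omega$ is $\1_\Sigma$. So a $\Z^n$-invariant set is a tiling by $\Omega$ exactly when its image is a tiling by $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Apply Lemma~\ref{lem:assemble} to the system of Lemma~\ref{lem:encode}. The resulting set $\Omega$ is a tile. If a translate of some $T_g$ were contained in a finitely generated group, then so would be $T_g$. The values of $g$ would then generate a finitely generated group, which is impossible. Dilating $\Omega$ makes its vertices integral.
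\end{proof}

\end{document}
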